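\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

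\title{On the structure of almost conformally flat orbifolds and ALE metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Schoen--Yau uniformization of conformally flat manifolds with positive scalar curvature to metrics whose Weyl tensor is small but not zero. A closed orbifold of dimension $n\geq7$ with Yamabe constant at least $\mu>0$ and $\|W\|_{L^{n/2}}\leq\eps(n,\mu)$ is the boundary at infinity of a convex cocompact quotient of a Hadamard manifold with curvature close to $-1$. No bound on the Ricci curvature or the topology is assumed. It follows that the orbifold is good, that its fundamental group is word hyperbolic, and that its universal cover is an open subset of the sphere with no homotopy below the middle dimension. Under a pointwise bound on $W$ the same holds for all $n\geq5$. For ALE manifolds with small Weyl curvature, we show that the groups at infinity inject into the fundamental group and that the positive mass theorem holds.
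\end{abstract}
\maketitle

\section{Introduction}

Locally conformally flat (LCF) manifolds of positive scalar curvature have a uniformization theory. Schoen and Yau \cite{SY} proved that a closed manifold of this kind is a quotient $\Omega/\Gamma$ of a domain in the sphere, and that $\Omega$ has no homotopy below the middle dimension. Izeki \cite{Iz} proved that $\Gamma$ is convex cocompact; see \cite{Deng} for recent consequences. Wang \cite{Wang} studied the orbifolds and ALE spaces that arise at the boundary of the moduli space of LCF Yamabe metrics with $Y\geq\mu_0$ and $\int|\mathrm{Ric}|^{n/2}<C_0$ \cite{Aku,TV}. That paper shows that the orbifolds are good, that the group of each ALE end injects into the fundamental group, and that the mass is non-negative.

All of these results start from the developing map, which ceases to exist as soon as the Weyl tensor $W$ is not identically zero. Here we show that their conclusions survive when $W$ is small. We keep the lower bound on the Yamabe constant and drop the bound on the Ricci curvature.

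Let $\mathfrak N(n,\mu,\eps)$ be the class of closed connected Riemannian orbifolds $(M^n,g)$ with $Y(M,[g])\geq\mu>0$ that satisfy at least one of the following conditions, where $R$ is the scalar curvature:
\begin{itemize}
\item[(W1)] $n\geq7$ and $\|W\|_{L^{n/2}}<\eps\mu$;
\item[(W2)] $n\geq5$, $R>0$ and $\max|W|\leq\eps\min R$.
\end{itemize}
Condition (W1) is conformally invariant. The class contains all connected sums of copies of $\Sp^1\times\Sp^{n-1}$ when $\mu$ is small, so it has unbounded topology.

\begin{definition}
Orbifolds are effective and have no boundary, and their singular sets may have any dimension. An orbifold is \textbf{good} if it is the quotient of a manifold by a properly discontinuous group.

A complete connected manifold is \textbf{ALE} of order $\tau>0$ if, outside a compact set, it is a finite union of ends $(\R^n\setminus B)/\Gamma_k$ on which $\partial^l(g-\delta)=O(|y|^{-\tau-l})$ for all $l$. Here $\Gamma_k\subset \mathrm O(n)$ is finite and acts freely on $\Sp^{n-1}$.
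\end{definition}

\subsection{Orbifold results}

Our main result replaces the Kleinian group by a group of isometries of an almost hyperbolic space.

\begin{theorem}\label{main}
For $n\geq5$, $\mu>0$ and $0<\eta<1$ there is $\eps>0$ with the following property. For every $(M,g)\in\mathfrak N(n,\mu,\eps)$ there are a complete simply connected manifold $\tilde X^{n+1}$ with $|\sec+1|\leq\eta$, a discrete group $\Gamma$ of isometries of $\tilde X$, and a closed convex $\Gamma$-invariant domain $\cD\subset\tilde X$ with smooth boundary, such that:
\begin{enumerate}[\rm(i)]
\item $\cD/\Gamma$ is compact, and its boundary is diffeomorphic to $M$;
\item the complement of $\cD/\Gamma$ in $X=\tilde X/\Gamma$ is $M\times(0,t_0)$, with a metric $(1+\eta)$-bi-Lipschitz to $t^{-2}(dt^2+g')$ for some $g'\in[g]$;
\item $\pi_j(\partial\cD)$ is trivial for $0\leq j<n/2$;
\item $X$ has a proper Morse function, bounded below, with all indices at most $n/2$.
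\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
There is $\eps=\eps(n,\mu)>0$ such that the following hold for every $(M,g)\in\mathfrak N(n,\mu,\eps)$.
\begin{enumerate}[\rm(i)]
\item $M$ is a good orbifold. Its universal cover is diffeomorphic to an open subset of $\Sp^n$ and has $\pi_j=0$ for $j<n/2$.
\item $\pi_1^{orb}(M)=\Gamma$ is word hyperbolic, of rational cohomological dimension at most $n/2$.
\item If $n\geq6$ and $\Gamma$ is torsion-free, then the diffeomorphism type of $M$ is determined by $\Gamma$ and the stable class of the tangent bundle of $X\simeq B\Gamma$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s:filling}.

\begin{remark}
In dimension four, manifolds with small Weyl curvature and positive Yamabe constant are classified by the Ricci flow \cite{CGY,CTZ,ChZ}. The general case there passes through positive isotropic curvature. This route is closed for $n\geq5$: the product of $\Sp^{n-k}$ with a hyperbolic $k$-manifold, $2\leq k<n/2$, is LCF with $R>0$ but does not have positive isotropic curvature. The higher dimensional pinching theorems \cite{HV,CWY} require the traceless Ricci tensor to be small as well. The convergence theorems of \cite{Aku2} require integral bounds on the whole curvature tensor. The general problem of relating the Yamabe constant to the Weyl energy is discussed in \cite{ABKS}.
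\end{remark}

\begin{remark}
Neither hypothesis can be dropped. The product of a teardrop with a sphere is a bad orbifold with $R>0$. The product of a shrinking flat $2$-torus with $\Sp^{n-2}$ has $Y>0$ and $\|W\|_{L^{n/2}}\to0$, and its fundamental group is not hyperbolic. The substance of the theorem is in the case of infinite $\Gamma$. When $\Gamma$ is finite, $\cD$ is a ball and $M$ is diffeomorphic to a linear quotient of $\Sp^n$.

Several points remain open here. Our $\eps$ is not explicit and depends on $\mu$. We do not treat the integral condition for $n=5,6$, or the group $\pi_{n/2}$ for even $n$. We do not claim that $M$ carries an LCF metric.
\end{remark}

\subsection{ALE results}

For a non-compact manifold, the Yamabe constant is defined with compactly supported test functions.

\begin{theorem}\label{ale}
Let $n\geq7$, $\mu>0$, and let $\eps$ be as in Corollary \ref{cor}. Let $(M^n,g)$ be an ALE manifold with $Y(M,[g])>\mu$ and $\|W\|_{L^{n/2}}<\eps\mu$.
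\begin{enumerate}[\rm(i)]
\item For every end, $\Gamma_k\to\pi_1(M)$ is injective.
\item If $R\geq0$, $R\in L^1$ and $\tau>\frac{n-2}{2}$, then every end has non-negative ADM mass. The mass of an end vanishes only if $(M,g)$ is Euclidean space.
\end{enumerate}
\end{theorem}

Theorem \ref{ale} is proved in Section \ref{s:ale}. For $W=0$ and $R\geq 0$ these conclusions are in \cite{Wang}. For general ALE manifolds the positive mass theorem is false \cite{LeB}.

The proof of Theorem \ref{main} takes place on the frame bundle $\cG$ of the tractor connection. The M\"obius group acts on $\cG$, and there is a canonical map $\cG\to\Sp^n$. In the LCF case this map restricts to a developing map on each horizontal leaf, and the leaf space is the frame bundle of the hyperbolic filling. In general there are no leaves, and we work instead with functions that are almost constant in horizontal directions. Section \ref{s:poincare} proves a Poincar\'e inequality that supplies such functions. Section \ref{s:limit} shows that in a limit they form the function algebra of a homogeneous space. Section \ref{s:filling} builds $X$ out of them.

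Several ideas are borrowed. Deducing integrability from self-adjointness goes back to Nelson \cite{Nel}, and Dirac operators with potentials are used on incomplete regions in \cite{CZ}. The Morse function is an averaged Busemann function, as in \cite{BCG,Nay}. The Appendix contains Allard's constancy lemma \cite{All} and an equivariant variant of the smoothing construction of \cite{FIKLN}.

\section{Preliminaries}

\subsection{The Yamabe constant and the choice of metric}

Put $E_g(\phi)=\int_M\frac{4(n-1)}{n-2}|d\phi|^2+R\phi^2$. Then
\[
Y(M,[g])=\inf\frac{E_g(\phi)}{\|\phi\|_{L^{2n/(n-2)}}^2},\qquad \lambda_1(g)=\inf\frac{E_g(\phi)}{\|\phi\|_{L^2}^2}.
\]
Concentrating a test function at a point shows that, if $Y\geq\mu$, every local group has order at most $(Y(\Sp^n)/\mu)^{n/2}$.

\begin{lemma}\label{gauge}
Let $(M,g)\in\mathfrak N(n,\mu,\eps)$. Put $p=n/2$ in case {\rm(W1)} and $p=7$ in case {\rm(W2)}. After a conformal change,
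\begin{equation}\label{H}
R\geq0,\qquad\lambda_1(g)\geq1,\qquad|W|^p\leq\eps^p(1+R).
\end{equation}
\end{lemma}

\begin{proof}
In case (W2), rescale so that $\min R=1$. In case (W1), start from a metric with $R>0$ and conformal Laplacian $L$. Choose a smooth function $v>0$ with $v\geq\eps^{-n/2}|W|^{n/2}$ and $\int v\leq\mu^{n/2}$. Small and large constants are sub- and supersolutions of $L\phi=v/\phi$, so there is a positive solution. The scalar curvature measure of $\phi^{4/(n-2)}g$ is $v\,dv_g$. In the new metric, therefore, $|W|^{n/2}\leq\eps^{n/2}R$ and $\mu\operatorname{Vol}^{(n-2)/n}\leq\int R\leq\mu^{n/2}$. Hence $\lambda_1\geq\mu\operatorname{Vol}^{-2/n}\geq1$.
\end{proof}

From now on we assume \eqref{H}, and we write
\[
a=\frac{n-2}2,\qquad c_0=\frac{n(n-2)}4,\qquad\alpha=\frac{2p-2}{p-2}.
\]
In both cases $p\geq3$ and $2<\alpha<n/2$. The inequality $\alpha<n/2$ is the reason for the restrictions on $n$.

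\subsection{Tractor frames and the developing map}

Let $G$ be the group of Lorentz transformations of $\R^{n+1,1}$ that preserve the time orientation. It is the M\"obius group of $\Sp^n$. Put $K=\mathrm O(n+1)$ and $N=\dim G$. An $\operatorname{Ad}K$-invariant inner product on the Lie algebra gives a left-invariant distance $d$ and a Haar measure on $G$. We write $B_r$ for the ball about the identity.

The tractor bundle \cite{BEG} is $\mathcal T=\R\bX\oplus TM\oplus\R\bY$, where $\bX,\bY$ are null, orthogonal to $TM$, and $\langle\bX,\bY\rangle=1$. If $\mathsf P$ is the Schouten tensor, the tractor connection and its curvature satisfy
\begin{equation}\label{tractor}
\begin{gathered}
\nabla_v\bX=v,\qquad\nabla_vw=\nabla^g_vw-\mathsf P(v,w)\bX-g(v,w)\bY,\qquad\nabla_v\bY=\mathsf P(v),\\
\Omega(u,v)\bX=0,\qquad\Omega(u,v)w=W(u,v)w-\mathsf C(u,v,w)\bX .
\end{gathered}
\end{equation}
The Cotton tensor $\mathsf C$ is a constant multiple of $\dv W$. The bundle, its metric and its connection are conformally invariant, and $\bX$ becomes $\bX/\phi$ for the metric $\phi^{-2}g$.

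Let $\cG$ be the bundle of isometries $e:\R^{n+1,1}\to\mathcal T_y$, $y\in M$, for which $e^{-1}\bX$ is future pointing. The local groups act freely on frames, so $\cG$ is a manifold. The group $G$ acts on it on the right and preserves the horizontal distribution. Define $s:\cG\to(0,\infty)$ and $x:\cG\to\Sp^n$ by
\[
e^{-1}\bX=s\cdot(x,1).
\]
Since $\nabla_v\bX=v$, we have $g=s^2|dx|^2$ on horizontal vectors. So every vector field $Y$ on $\Sp^n$ has a horizontal lift $Y^\sharp$ with $dx(Y^\sharp)=Y$. Replacing $Y$ by $Y^\sharp$ lifts every first order operator on $\Sp^n$ to the bundles pulled back by $x$.

From now on $\nabla$, $\dv$ and the Dirac operator $D$ denote the lifts of these operators from the unit sphere, and $\Delta=\dv\nabla$. Integrals and $L^2$ norms $\|\cdot\|$ refer to the conformally invariant measure
\[
dm=|\Sp^n|^{-1}s^{-n}\,dv_g\,de,
\]
where $de$ is the Haar measure on the fibres. Let $j_\gamma$ be the conformal factor of $\gamma^{-1}\in G$ on $\Sp^n$. Then
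\begin{equation}\label{transl}
x(e\gamma)=\gamma^{-1}x(e),\qquad s(e\gamma)=s(e)/j_\gamma(x(e)),
\end{equation}
and right translation by $\gamma$ has Jacobian $j_\gamma^n$.

Let $V=(V_1,\dots,V_N)$ be the vertical fields generated by an orthonormal basis of the Lie algebra. Embedding bundles over $\Sp^n$ in trivial ones, we put
\[
|\psi|_k=\sum_{l\leq k}|V^l\psi|,\qquad\|\psi\|_k=\big\||\psi|_k\big\|.
\]
By \eqref{transl}, all vertical derivatives of $\log s$ are bounded, $V_l$ has bounded divergence, and $[V_l,Y^\sharp]$ is again a lift. Finally put
\[
U=s^a,\qquad\beta=\nabla\log U,\qquad q=\tfrac{n-2}{4(n-1)}Rs^2,\qquad\sW=s^2|W|_g .
\]

\begin{lemma}\label{calc}
\begin{enumerate}[\rm(i)]
\item The divergence of $Y^\sharp$ with respect to $m$ is $(\dv Y)\circ x$.
\item $-\Delta U+c_0U=qU$. Equivalently, $\dv\beta+|\beta|^2+q=c_0$.
\item $[Y_1^\sharp,Y_2^\sharp]-[Y_1,Y_2]^\sharp$ is a finite sum of terms $AV_l$ and $(Y^\sharp A)V_l$, where the functions $A$ satisfy $|A|_1\leq C\sW$. The fields $Y$ and the constant $C$ depend only on $Y_1,Y_2$.
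\end{enumerate}
\end{lemma}

\begin{proof}
Fix $e$. Choose locally a metric $\hat g=\phi^{-2}g$ for which $\hat s=s/\phi$ has value $1$ and zero horizontal differential at $e$. In this scale $e^{-1}v=(dx(v),0)$ and $e^{-1}\bY=\frac12(x,-1)$ at $e$. By \eqref{tractor}, the horizontal $\hat g$-Hessians at $e$ are
\[
\operatorname{Hess}\hat s=\tfrac12\hat g-\hat{\mathsf P},\qquad\operatorname{Hess}x=-\hat g\,x .
\]
So at $e$ the map $dx$ is an isometry onto $T_x\Sp^n$ and is parallel. Horizontal lifts of vector fields on $M$ preserve $de$, and (i) follows. Since $U=\phi^a\hat s^a$, we get $-\Delta U+c_0U=(-\hat\Delta+a\operatorname{tr}\hat{\mathsf P})\phi^a$ at $e$. This equals $qU$ by the transformation law of scalar curvature, which proves (ii).

The vertical part of $[Y_1^\sharp,Y_2^\sharp]$ is generated by $-e^{-1}\Omega(Y_1^\sharp,Y_2^\sharp)e$. This element of the Lie algebra kills $(x,1)$. It therefore does not move $x$, and the horizontal part of the bracket is $[Y_1,Y_2]^\sharp$. The element is determined by its values on $T_x\Sp^n\times\{0\}$, which by \eqref{tractor} are linear in $W$ and $\hat{\mathsf C}$. Transport $W$ by $dx$ to a $(3,1)$-tensor $W'$ on $T_x\Sp^n$. This tensor is conformally invariant and $G$-equivariant, and it has norm $\sW$. Hence $|W'|_1\leq C\sW$. Since $dx$ is parallel at $e$, the tensor $\hat{\mathsf C}$ is transported to a constant multiple of $\dv W'$. This gives (iii).
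\end{proof}

Thus second order identities on the sphere hold on $\cG$, up to an error in which $W$ is not differentiated.

\begin{lemma}\label{transfer}
Let $P_k,Q_k$ be finitely many operators of order at most one between Hermitian bundles on $\Sp^n$, with $\sum Q_k^*P_k=0$. Let $\phi,\psi\in W^{1,2}_{loc}(\cG)$, one of them with compact support. Then
\[
\Big|\sum\int\langle P_k\phi,Q_k\psi\rangle\Big|\leq C\cE(\phi,\psi),\qquad
\cE(\phi,\psi)=\int\sW\big(|\nabla\phi||\psi|_1+|\phi|_1|\nabla\psi|+|\phi|_1|\psi|_1\big).
\]
\end{lemma}

\begin{proof}
By density we may take $\phi,\psi$ smooth. By Lemma \ref{calc}(i), lifting commutes with formal adjoints. In local coordinates on $\Sp^n$, the composition $\sum Q_k^*P_k$ on $\cG$ is then a combination of commutators of lifted coordinate fields. By Lemma \ref{calc}(iii), it suffices to bound $\int A\,(V_l\phi)\psi$ and $\int(Y^\sharp A)(V_l\phi)\psi$ for scalar $\phi,\psi$. The first is immediate. In the second, integrate $Y^\sharp$ by parts. The only term not of the required form is $\int A\psi\,Y^\sharp V_l\phi$. In it, commute the two fields and integrate $V_l$ by parts.
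\end{proof}

\section{A Poincar\'e inequality on the frame bundle}\label{s:poincare}

In this section constants depend only on $n$, unless a subscript or the statement says otherwise. Let $H^1$ be the completion of $C_c^\infty(\cG)$ for $\|f\|_{H^1}^2=\|f\|^2+\|\nabla f\|^2$. Note that only horizontal derivatives appear. We use the corresponding self-adjoint realization of $\Delta$.

\subsection{Hardy and Sobolev inequalities}

\begin{lemma}\label{hardy}
For $f\in H^1$,
\begin{equation}\label{e:hardy}
\int(|\beta|^2+q+s^2)f^2\leq C\|f\|_{H^1}^2 .
\end{equation}
If moreover $0\leq f\leq1$ and $|Vf|\leq\Lambda$ with $\Lambda\geq1$, then
\begin{equation}\label{e:sob}
m\{f\geq\tfrac12\}\leq C(n,\mu)\,\Lambda^N\|f\|_{H^1}^{2n/(n-2)} .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying Lemma \ref{calc}(ii) by $f^2$ and integrating by parts bounds $\int(|\beta|^2+q)f^2$. Define $\bar f$ on $M$ by $\bar f(y)^2=\int_{\cG_y}(f/U)^2de$. Lemma \ref{calc}(ii) and Kato's inequality give
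\[
\int|\nabla f|^2+c_0f^2=\int U^2|\nabla(f/U)|^2+qf^2\geq c\,E_g(\bar f).
\]
Since $\int s^2f^2dm=|\Sp^n|^{-1}\int_M\bar f^2$ and $\lambda_1\geq1$, we obtain \eqref{e:hardy}.

Let $y$ be a regular point and let $e\in\cG_y$ have $f(e)\geq\frac12$. Then $f\geq\frac14$ on $eB_{1/4\Lambda}$, so $s(e)^{2-n}\leq C\Lambda^N\bar f(y)^2$. Therefore
\[
\int_{\cG_y\cap\{f\geq1/2\}}s^{-n}de\leq C\big(\Lambda^N\bar f(y)^2\big)^{2/(n-2)}\bar f(y)^2 .
\]
Integrate over $M$ and use $Y\geq\mu$.
\end{proof}

\subsection{The Dirac equation}

Spinors are pulled back from $\Sp^n$, so $M$ need not be spin. For $T\geq3$, let $\chi=\chi(s)$ be a cutoff that equals $1$ for $s\leq T$ and $0$ for $s\geq T^2$, with $|\nabla\chi|\leq C|\beta|/\log T$ and $|V\chi|\leq C$.

\begin{lemma}\label{dirac}
Let $T\geq3$ and $\eps\leq\eps(n,T)$. For every spinor $F$ with $\|F\|_3<\infty$ there is a spinor $\psi\in W^{1,2}(\cG)$, compactly supported in $\{s\leq T^2\}$, such that
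\[
\|\nabla\psi\|+\|\psi\|_1\leq C\|F\|_3,\qquad\big\|\sW|\psi|_1\big\|\leq C_T\eps\|F\|_3,
\]
\[
\big\|(D+a+\tfrac i4)\psi-\chi F\big\|\leq\frac{C}{\log T}\|F\|_3 .
\]
\end{lemma}

\begin{proof}
The function $\sW$ is not small where $s$ is large, so we damp the equation there. Put
\[
\omega=\tfrac14\big(1+(s/T^3)^\alpha\big),\qquad w=1/\omega .
\]
Then $\nabla w=-bw\beta$ for a function $b$ with $0\leq b\leq b_0:=\alpha/a<\frac n{n-2}$. For a spinor $\psi$, set
\[
I(\psi)=\int w\big(|\nabla\psi|^2+(|\beta|^2+q)|\psi|^2\big),\qquad J(\psi)=\int w|D\psi|^2+\omega|\psi|_3^2 .
\]

\emph{Step 1: the curvature term.} Put $\Lambda^2=1+q/\omega^2$. By \eqref{H} and the choice of $\alpha$,
\[
\sW^p\leq C\eps^ps^{2p-2}(s^2+q)\leq C_T\eps^p\omega^p\Lambda^2 .
\]
As $p\geq3$, this gives
\begin{equation}\label{Wbound}
\sW\leq C_T\eps\,\omega\Lambda^{2/3}.
\end{equation}
On $B_1\subset G$, the interpolation inequality $\|u\|_{W^{1,2}}\leq C\|u\|_{L^2}^{2/3}\|u\|_{W^{3,2}}^{1/3}$ implies
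\[
\Lambda^{4/3}\|u\|^2_{W^{1,2}}\leq C\big(\Lambda^2\|u\|_{L^2}^2+\|u\|_{W^{3,2}}^2\big).
\]
Apply this to $u(\gamma)=\psi(e\gamma)$, multiply by $\omega(e)$ and integrate in $e$. Translations by $B_1$ change $m$, $\omega$ and $\Lambda$ by bounded factors, so
\begin{equation}\label{Wterm}
\int w\sW^2|\psi|_1^2\leq C_T\eps^2\big(I(\psi)+J(\psi)\big).
\end{equation}

\emph{Step 2: $I(\psi)\leq CJ(\psi)$ for compactly supported $\psi$, with $C$ independent of $T$.} Put $\phi=|\psi|$. Apply Lemma \ref{transfer} to the identity $D^2=\nabla^*\nabla+\frac{n(n-1)}4$ and the pair $\psi,w\psi$. By \eqref{Wterm},
\[
\int w\big(|\nabla\psi|^2-b\,\phi\,\beta\cdot\nabla\phi\big)\leq\int w\big(|D\psi|^2+b_0|\beta|\phi|D\psi|\big)+C_T\eps(I+J).
\]
Multiplying Lemma \ref{calc}(ii) by $w\phi^2$ gives
\[
\int w\Big(-2\phi\,\beta\cdot\nabla\phi+\big((1+b)|\beta|^2+q\big)\phi^2\Big)=c_0\int w\phi^2 .
\]
Splitting $\nabla\psi$ into its twistor and Dirac parts gives the refined Kato inequality
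\[
|\nabla\phi|\leq\sqrt{\tfrac{n-1}n}\,|\nabla\psi|+|D\psi|.
\]
So for each $\kappa<\frac n{n-1}$ there are $c,C>0$ with $|\nabla\psi|^2\geq\kappa|\nabla\phi|^2+c|\nabla\psi|^2-C|D\psi|^2$. Add $b_0/2$ times the second integral formula to the first. The left side then contains the quadratic form
\[
\kappa|\nabla\phi|^2-(b+b_0)\,\phi\beta\cdot\nabla\phi+\tfrac{b_0}2(1+b)|\phi\beta|^2 ,
\]
which is positive definite when $(b+b_0)^2<2\kappa b_0(1+b)$. At $b=b_0$ this reads $\kappa>2b_0/(1+b_0)$. It can be arranged with $1<\kappa<\frac n{n-1}$, precisely because $b_0<\frac n{n-2}$. At $b=0$ it holds because $b_0<2$. By convexity it holds uniformly for $0\leq b\leq b_0$. Hence
\[
cI\leq CJ+C\sqrt{IJ}+C_T\eps(I+J),
\]
and the claim follows for small $\eps$.

\emph{Step 3: solving the equation.} Fix a positive definite metric on $\mathcal T$, and let $\varrho(e)$ be the logarithm of the Hilbert--Schmidt norm of $e$. This function is proper, its vertical derivatives are bounded, and $|\nabla\varrho|\leq C_Ms$. Cutting off at $\varrho\approx l$ gives compactly supported functions $\zeta_l\to1$ with bounded vertical derivatives and $|\nabla\zeta_l|\leq C_Ms/l$.

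The symmetric first order operator $\mathsf B=w^{1/2}(D+a)w^{1/2}$ has $|[\mathsf B,\zeta_l]|\leq C_Mws/l$, which tends to $0$ uniformly. By Friedrichs' lemma, $\mathsf B$ is essentially self-adjoint on $C_c^\infty$. So $\psi_1=w^{1/2}(\mathsf B+i)^{-1}w^{1/2}F$ solves
\[
(D+a+i\omega)\psi_1=F .
\]

For $\gamma$ near the identity, let $\psi^\gamma(e)$ be $j_\gamma^{(n-1)/2}\psi(e\gamma)$, transported by the unitary lift of the M\"obius map to spinors. Conformal covariance of the Dirac operator gives $D\psi^\gamma=j_\gamma(D\psi)^\gamma$. Therefore
\[
\omega^{1/2}\psi_1^\gamma=(\mathsf B+i+E_\gamma)^{-1}w^{1/2}j_\gamma F^\gamma,\qquad E_\gamma=w\big(j_\gamma(a+i\omega(\cdot\,\gamma))-a-i\omega\big).
\]
The multiplication operator $E_\gamma$ vanishes at $\gamma=1$. It is smooth in $\gamma$ in the operator norm, with bounds independent of $T$ and $M$. Differentiating three times gives $\int\omega|\psi_1|_3^2\leq C\|F\|_3^2$. By the equation, $J(\psi_1)\leq C\|F\|_3^2$.

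The system $(D,V)$ is overdetermined elliptic, so $\psi_1\in W^{1,2}_{loc}$. Apply Step 2 to $\zeta_l\psi_1$ and let $l\to\infty$. Since $ws^2\leq C_T\omega$, the terms containing $\nabla\zeta_l$ tend to zero, and $I(\psi_1)\leq C\|F\|_3^2$.

Finally take $\psi=\zeta_l\chi\psi_1$ with $l$ large. On $\{s\leq T^2\}$ we have $|\omega-\frac14|\leq1/T$, and
\[
(D+a+\tfrac i4)(\chi\psi_1)-\chi F=\nabla\chi\cdot\psi_1+i(\tfrac14-\omega)\chi\psi_1 .
\]
The three estimates follow from the bounds on $I(\psi_1)$ and $J(\psi_1)$ and from \eqref{Wterm}.
\end{proof}

\subsection{The spectral gap}

\begin{lemma}\label{gap}
Let $\theta>0$ and $\eps\leq\eps(n,\theta)$. If $f$ is a real function in the domain of $\Delta$ and $V^kf\in H^1$ for $k\leq3$, then
\[
\|\nabla f\|\leq4\|\Delta f\|+\theta\mathcal N,\qquad\mathcal N=\|\Delta f\|+\sum_{k\leq3}\|V^kf\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Write $o(1)$ for quantities that become small when first $T$ is chosen large and then $\eps$ small. Let $\psi_0$ be a unit Killing spinor on $\Sp^n$ with $\nabla_Y\psi_0=-\frac12Y\cdot\psi_0$. For functions on the sphere,
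\begin{equation}\label{killing}
(D+a)(\nabla f\cdot\psi_0)=-(\Delta f)\psi_0 .
\end{equation}
On $\cG$ put $F=\nabla f\cdot\psi_0$. Then $|F|=|\nabla f|$ and $\|F\|_3\leq C\mathcal N$. Let $\psi$ be given by Lemma \ref{dirac}.

We have $\cE(\psi,\psi)\leq o(1)\mathcal N^2$. By Lemma \ref{transfer} and the Lichnerowicz formula, $\|D\psi\|\geq\frac{n-1}2\|\psi\|-o(1)\mathcal N$. Since $D+a$ is symmetric and $\frac{n-1}2-a=\frac12$, it follows that
\[
\|\psi\|\leq2\|(D+a+\tfrac i4)\psi\|+o(1)\mathcal N\leq2\|F\|+o(1)\mathcal N .
\]
On the support of $\psi$, \eqref{Wbound} gives $\sW^2\leq C_T\eps^2(1+q)$. With \eqref{e:hardy} applied to $f$ and $Vf$, this shows $\cE(f,\psi)\leq o(1)\mathcal N^2$. Now apply Lemma \ref{transfer} to \eqref{killing}:
\[
\int\chi|F|^2\leq\Big|\int\langle F,(D+a+\tfrac i4)\psi\rangle\Big|+o(1)\mathcal N^2\leq\big(\|\Delta f\|+\tfrac14\|F\|\big)\|\psi\|+o(1)\mathcal N^2 .
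\]
On the other hand, by \eqref{e:hardy},
\[
\int(1-\chi)|\nabla f|^2=-\int(1-\chi)f\Delta f+\int f\,\nabla\chi\cdot\nabla f\leq\frac{C\mathcal N^2}{\log T}.
\]
Adding, we find $\frac12\|F\|^2\leq2\|\Delta f\|\|F\|+o(1)\mathcal N^2$, which proves the lemma.
\end{proof}

\begin{proposition}\label{poincare}
Let $0<\theta<1$ and $\eps\leq\eps(n,\theta)$. For each $f_0\in H^1$ with $\|f_0\|_3<\infty$ there is $f\in H^1$ with
\[
\|\nabla f\|\leq\theta\|f_0\|,\qquad\|f-f_0\|\leq5\|\nabla f_0\|+\theta\|f_0\|_3 .
\]
\end{proposition}

\begin{proof}
Put $t=\theta^{-2}$ and $f=(1-t\Delta)^{-1}f_0$. This gives the first inequality. The translate $f^\gamma=f(\cdot\,\gamma)$ solves
\[
\int j_\gamma^nf^\gamma\phi+t\,j_\gamma^{n-2}\nabla f^\gamma\cdot\nabla\phi=\int j_\gamma^nf_0^\gamma\phi\qquad(\phi\in H^1).
\]
The coefficients are smooth in $\gamma$. Differentiating in $\gamma$ shows that $\mathcal N\leq C\|f_0\|_3$. By Lemma \ref{gap} with a parameter $\theta'$,
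\[
\|f-f_0\|^2=t\langle\nabla f,\nabla f_0-\nabla f\rangle\leq t\|\nabla f\|\|\nabla f_0\|\leq\big(4\|f-f_0\|+Ct\theta'\|f_0\|_3\big)\|\nabla f_0\| .
\]
Choose $\theta'$ with $Ct\theta'\leq\theta$.
\end{proof}

\section{Limits in the moduli space}\label{s:limit}

Let $(M_i,g_i)\in\mathfrak N(n,\mu,\eps_i)$ with $\eps_i\to0$, normalized by \eqref{H}. Fix a non-principal ultrafilter. Limits in $i$ and the words ``almost all $i$'' refer to it. It suffices to prove the conclusion of Theorem \ref{main} for almost all $i$. From now on constants may depend on $n$ and $\mu$.

Let $\bH$ be the Hilbert space of bounded sequences $f_i\in L^2(\cG_i)$, modulo those with $\lim\|f_i\|=0$. For subsets $S_i\subset L^2(\cG_i)$, let $\lim S_i\subset\bH$ be the set of classes of bounded sequences $f_i\in S_i$. This set is closed. We often use the following principle: an estimate that holds in the limit along every sequence of base points holds, with a slightly worse constant, at all base points for almost all $i$.

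\subsection{Almost parallel functions}

Call a sequence of compactly supported real Lipschitz functions $f_i$ \textbf{tame} if
\[
\sup|f_i|,\qquad\sup|Vf_i|,\qquad\|\nabla f_i\|,\qquad m\big(\{f_i\neq0\}B_1\big)
\]
are bounded. Let $\cB\subset\bH$ consist of the classes of tame sequences. Let $\cA\subset\cB$ consist of the classes of those with $\lim\|\nabla f_i\|=0$. Both are $G$-invariant algebras, closed under composition with Lipschitz functions that vanish at the origin. They are also closed under mollification,
\[
f*\phi_c(e)=\int f(e\gamma)\phi_c(\gamma)\,d\gamma,
\]
where $\phi_c$ is a standard mollifier supported in $B_c$. If $\|f_i\|$ and $\sup|Vf_i|$ are bounded, then $\{|f_i|>c\}B_1$ has bounded measure for each $c>0$, by Chebyshev's inequality for $e\mapsto\int_{B_2}f_i(e\gamma)^2d\gamma$.

\begin{lemma}\label{dist}
If $(f_i)$ is tame, its class $f$ satisfies $\operatorname{dist}(f,\cA)\leq C\lim\|\nabla f_i\|$.
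\end{lemma}

\begin{proof}
After mollifying we may assume that $\|f_i\|_3$ is bounded. Proposition \ref{poincare}, with $\theta_i\to0$, gives $f_i'$ with $\|\nabla f_i'\|\to0$ and $\|f-f'\|\leq5\lim\|\nabla f_i\|$. By approximation and truncation we may take $f'_i$ Lipschitz, compactly supported and uniformly bounded. Mollify $f_i'$ at scale $c$ and compose with $t\mapsto\operatorname{sgn}(t)(|t|-c)_+$. The result lies in $\cA$. Its distance from $f$ is at most $C\lim\|\nabla f_i\|+O(c)$.
\end{proof}

On $\cA$ we have the faithful positive functional $\int f=\lim\int f_i\,dm$. A smooth function on $\Sp^n$ of mean zero is a divergence. So by Lemma \ref{calc}(i),
\begin{equation}\label{equi}
\lim\int\varphi(x)f_i\,dm=\int_{\Sp^n}\varphi\,dx\cdot\int f\qquad(f\in\cA),
\end{equation}
where $dx$ is the round probability measure. Taking $\varphi=j_\gamma^n$ shows that the functional is $G$-invariant.

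By Gelfand's theorem, the completion of $\cA$ for the norm $\lim_{k\to\infty}(\int|f|^k)^{1/k}$ is $C_0(Z)$ for a locally compact space $Z$. The functional gives a Radon measure of full support on $Z$, again written $m$. Since $|Vf_i|$ is bounded, $G$ acts continuously on $Z$, and it preserves $m$. By \eqref{equi} we obtain an equivariant isometric embedding
\[
L^2(\Sp^n\times Z)\subset\bH ,
\]
where $G$ acts on $\Sp^n$ as in \eqref{transl}. By the Stone--Weierstrass theorem, continuous functions of $x$ and of finitely many elements of $\cA$ can be computed either on $\Sp^n\times Z$ or on representatives.

\begin{lemma}\label{meas}
$\cB\subset L^2(\Sp^n\times Z)$.
\end{lemma}

\begin{proof}
Let $f^\perp$ be the component of $f\in\cB$ orthogonal to $L^2(\Sp^n\times Z)$. Multiplication by functions of $x$ preserves this subspace and its complement. Lemma \ref{dist}, applied to $f(\cdot\,\gamma^{-1})$, therefore gives
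\[
\langle j_\gamma^nf^\perp,f^\perp\rangle\leq C\lim\int j_\gamma^{n-2}|\nabla f_i|^2 .
\]
Replace $\gamma$ by $k\gamma$ and average over $k\in K$. The left side becomes $\|f^\perp\|^2$. The right side is at most $C_f\int j_\gamma^{n-2}dx$, which tends to $0$ as $\gamma\to\infty$.
\end{proof}

\subsection{The limit is homogeneous}

\begin{lemma}\label{orbits}
For $0<r\leq1$ there is $c(r)>0$ such that $m(z\bar B_r)\geq c(r)$ for all $z\in Z$. Every $G$-orbit in $Z$ is open.
\end{lemma}

\begin{proof}
Let $Q$ be a compact neighbourhood of $z$, and put $m_l=m(Q\bar B_{2^{-l}r})$. Mollifying a cutoff function, we find $f\in\cA$ with $0\leq f_i\leq1$ and $|Vf_i|\leq C2^l/r$ that equals $1$ on $Q\bar B_{2^{-l-1}r}$ and is supported arbitrarily near $Q\bar B_{2^{-l}r}$. By \eqref{e:sob},
\[
m_{l+1}\leq C(2^l/r)^Nm_l^{n/(n-2)} .
\]
If $m_0$ is less than a suitable $c(r)$, this forces $m_l\to0$. That is impossible, since $m_l\geq m(Q)>0$. Shrinking $Q$ to $z$ proves the first claim.

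It follows that a maximal family of points $z_l\in Q$ with disjoint sets $z_l\bar B_r$ is finite. The compact sets $z_l\bar B_{2r}$ cover $Q$. Discarding those that miss $z$ shows that $z\bar B_{4r}$ is a neighbourhood of $z$.
\end{proof}

So $Z$ is a disjoint union of homogeneous spaces $\Gamma_z\backslash G$, where $\Gamma_z$ is the stabilizer of $z$. If $\Gamma_z$ is discrete, then $m$ is a constant multiple $\Theta$ of the Haar measure on that orbit.

\begin{lemma}\label{integer}
If $\Gamma_z$ is discrete, then $\Theta$ is a positive integer.
\end{lemma}

\begin{proof}
By mollification we find $y=(y^1,\dots,y^N)$ and $\zeta\geq0$, with components and vertical derivatives in $\cA$, that have the following properties. The map $y$ embeds a neighbourhood $O$ of $z$ in $\R^N$. The function $\zeta$ is supported in $O$ and equals $1$ on a smaller neighbourhood $O'$. Identify $O$ with $y(O)$. Choose representatives with $\zeta_i\geq0$, and put
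\[
\Phi_i=(x,y_i):\cG_i\to\Sp^n\times\R^N,\qquad\nu_i=(\Phi_i)_*(\zeta_i\,m).
\]
Then $\nu_i$ converges weakly to $\zeta\,dx\,dm$.

Let $E$ be a field $Y^\sharp$ or $V_l$. Let $\bar E$ be the corresponding field on $\Sp^n\times O$, namely $(Y,0)$ or the generator of the diagonal action, extended smoothly away from the support of $\zeta$. Since $\nabla y_i\to0$ and $V_ly_i\to V_ly$,
\begin{equation}\label{dPhi}
\int\zeta_i\,|d\Phi_i(E)-\bar E\circ\Phi_i|\,dm\to0 .
\end{equation}
The divergence of $\zeta_iE$ is bounded in $L^1$. Integration by parts gives
\[
\Big|\int\bar E\varphi\,d\nu_i\Big|\leq C\sup|\varphi|+o(1)\sup|d\varphi|
\]
for all test functions $\varphi$. The fields $\bar E$ span the tangent spaces. By Lemma \ref{allard}, $\nu_i$ converges in total variation locally on $\Sp^n\times O'$.

By \eqref{dPhi}, after discarding a set of $\zeta_im$-measure $o(1)$, we have $\zeta_i=1+o(1)$ over $\Sp^n\times O'$, and $\Phi_i$ has Jacobian $1+o(1)$ there with respect to $m$ and $dx\,d\gamma$. By the area formula, $\nu_i$ differs by $o(1)$ in total variation from $dx\,d\gamma$ times an integer-valued function. These functions converge to $\Theta$ in $L^1_{loc}$.
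\end{proof}

For $r>0$ put $\rho(\gamma)=(r-d(1,\gamma))_+$. For $z\in Z$ put $\rho_z=(r-d(z,\cdot))_+$ on the orbit of $z$, using the quotient distance, and $\rho_z=0$ on the other orbits.

\begin{lemma}\label{radius}
If $r$ is small in terms of $n$ and $\mu$, the following holds. Suppose $\|\rho_z\|^2<2\|\rho\|^2_{L^2(G)}$. Then $m$ is the Haar measure on the orbit of $z$, and $\Gamma_{z'}\cap B_{10r}=\{1\}$ for all $z'$ in this orbit.
\end{lemma}

\begin{proof}
The hypothesis gives $m(zB_{r/2})\leq Cr^N$. Put $A=(\Gamma_z\cap B_1)B_{r/2}$. For each $z'\in zB_1$, the set of $\gamma\in B_3$ with $z'\gamma\in zB_{r/2}$ contains a left translate of $A$. By Fubini's theorem,
\[
m(zB_1)\,|A|\leq|B_3|\,m(zB_{r/2}).
\]
So $|A|\leq Cr^N$ by Lemma \ref{orbits}. If $\Gamma_z\cap B_{10r}$ contained an element other than $1$, its powers would leave a fixed neighbourhood of $1$ in steps shorter than $10r$. This would give $|A|\geq cr^{N-1}$, which is impossible for small $r$.

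Hence $\Gamma_z$ is discrete and $\|\rho_z\|^2=\Theta\|\rho\|^2$. Lemma \ref{integer} gives $\Theta=1$. Then $\|\rho_{z'}\|\leq\|\rho\|$ for every $z'$ in the orbit, and the same argument applies to $z'$.
\end{proof}

Fix such an $r$. We also require that $10r$ is less than the injectivity radius of $G$, and that $B_{10r}$ contains no non-trivial element of order at most $(Y(\Sp^n)/\mu)^{n/2}$. Let $Z_1$ be the union of the orbits described in Lemma \ref{radius}.

\subsection{Recognizing the points of the limit}

Let $\cS_i(\delta)$ be the set of compactly supported Lipschitz functions $f:\cG_i\to[0,r]$ with
\[
|Vf|\leq1,\qquad\|\nabla f\|\leq\delta,\qquad\big|\,\|(f-c)_+\|-\|(\rho-c)_+\|\,\big|\leq\delta\quad\text{for all }c\geq0 .
\]
This set is $K$-invariant.

\begin{proposition}\label{points}
There are $\delta_i>0$ such that $\cS_i=\cS_i(\delta_i)$ satisfies $\lim\cS_i=\{\rho_z:z\in Z_1\}$.
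\end{proposition}

\begin{proof}
We first show that $\rho_z\in\lim\cS_i(\delta)$ for $z\in Z_1$ and $\delta>0$. Approximate $\rho_z$ uniformly by a mollified element $f\in\cA$, supported near $zB_r$, with $0\leq f_i\leq r$. Put
\[
\tilde f_i(e)=\inf_\gamma\big(f_i(e\gamma)+d(1,\gamma)\big).
\]
Then $0\leq\tilde f_i\leq f_i$ and $|V\tilde f_i|\leq1$. Also $|\nabla\tilde f_i|(e)\leq C\sup_{\gamma\in B_1}|\nabla f_i|(e\gamma)$, which tends to $0$ in $L^2$ because $f_i$ is mollified. The class $\tilde f$ is given by the same formula on $Z$. Since $\rho_z$ is $1$-Lipschitz, $\tilde f$ is as close to $\rho_z$ as we like.

Conversely, fix a small $c>0$, and let $f\in\lim\cS_i(\delta)$ with $\delta$ much smaller than $c$. We claim that $f$ is within $C\sqrt c$ of some $\rho_z$ with $z\in Z_1$. By Lemma \ref{dist}, $(f-c)_+$ is within $C\delta$ of some $f'\in\cA$ with $0\leq f'\leq r$. Put $f^1=(f-c)_+*\phi_c$ and $f^2=f'*\phi_c$. Then
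\[
(f-2c)_+\leq f^1\leq f,\qquad|Vf^1|\leq1+Cc,\qquad\|f^2-f^1\|+c\|V(f^2-f^1)\|\leq C\delta .
\]
The function $(|Vf^2|-1-Cc)_+$ on $Z$ has Lipschitz constant at most $C/c^2$ and $L^2$ norm at most $C\delta/c$. By Lemma \ref{orbits}, it is at most $c$ everywhere when $\delta$ is small. Moreover,
\[
\|(f^2-r+3c)_+\|\geq\|(\rho-r+c)_+\|-C\delta>0 .
\]
So $f^2(z)\geq r-3c$ at some point $z$, and hence $f^2\geq(\rho_z-Cc)_+$.

Now $\|f^2\|\leq\|\rho\|+C\delta$. This bounds $m(zB_{r/2})$. It also bounds $m(zB_r)$, because $B_r$ is covered by boundedly many right translates of $B_{r/2}$. Hence $\|\rho_z\|\leq\|\rho\|+Cc$. By Lemma \ref{radius}, $z\in Z_1$ and $\|\rho_z\|=\|\rho\|$. For $0\leq u\leq v$ we have $\|v-u\|^2\leq\|v\|^2-\|u\|^2$. Applying this to $(\rho_z-Cc)_+\leq f^2$ and to $(f-2c)_+\leq f$ proves the claim.

So there is a positive function $\Psi(\delta)\to0$ such that, for fixed $\delta'\leq\delta$ and almost all $i$, the set $\cS_i(\delta)$ lies within distance $\Psi(\delta)$ of $\cS_i(\delta')$. Let $\delta_i=1/k_i$, where $k_i$ is the largest $k\leq i$ for which this holds with $\delta'=1/k$ and all $\delta=1/l$, $l\leq k$. Then $\delta_i\to0$. The two inclusions follow, since both sets in the statement are closed.
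\end{proof}

\section{The filling and the proof of Theorem \ref{main}}\label{s:filling}

\subsection{The almost hyperbolic orbifold}

Fix a smooth non-decreasing function $\bb:[0,r]\to[0,1]$ that vanishes on $[0,r/2]$ and equals $1$ near $r$. Put $\sigma=\bb(\rho)$ and $\sigma_z=\bb(\rho_z)$. Then $\lim\bb(\cS_i)=\{\sigma_z:z\in Z_1\}$.

The left translates of $\sigma$ form a smooth submanifold $\Sigma\cong G$ of $L^2(G)$. The induced metric is left-invariant and right $K$-invariant, so $\Sigma/K$ has constant negative curvature. We multiply all induced metrics below by the constant that makes this curvature $-1$.

By Lemma \ref{radius}, for $z\in Z_1$ the set $\{\sigma_{z\gamma}:\gamma\in\bar B_{4r}\}$ is congruent to the corresponding piece $\Sigma_0$ of $\Sigma$. Also $\sigma_{z'}\perp\sigma_z$ unless $z'\in zB_r$. A compact subset of $\bH$ can be approximated by a finite dimensional subspace, and an orthonormal basis of this subspace lifts to $L^2(\cG_i)$. Hence, uniformly in $f\in\bb(\cS_i)$, the set $\bb(\cS_i)$ is $o(1)$-close in the ball $B(f,\|\sigma\|)$ to a congruent copy of $\Sigma_0$.

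The group $K$ acts unitarily on $L^2(\cG_i)$. Lemma \ref{smooth} gives closed $K$-invariant submanifolds $\cP_i\subset L^2(\cG_i)$, within $o(1)$ of $\bb(\cS_i)$, with
\[
\lim\cP_i=\{\sigma_z:z\in Z_1\}.
\]
Near any sequence of base points they converge to $\Sigma$ in $C^{10}$. In particular they are complete, and two points of $\cP_i$ at intrinsic distance more than a fixed constant have inner product $o(1)$.

The action of $k\in K$ sends $\sigma_z$ to $\sigma_{zk^{-1}}$. It is uniformly Lipschitz in $k$ on $\bb(\cS_i)$. So the isometric actions of $K$ on $\cP_i$ converge, locally uniformly, to the action on $\Sigma$. The Killing fields that generate them are locally bounded. Otherwise, a normalized limit would be a non-zero Killing field with trivial flow. The Killing equation then shows that they converge together with their derivatives. Thus $K$ acts locally freely, and by O'Neill's formula
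\[
X_i=\cP_i/K
\]
is a complete Riemannian orbifold with $|\sec+1|=o(1)$.

\subsection{The end of the filling}

\begin{lemma}\label{collar}
For almost all $i$ there are $t_i>0$ and an open embedding $M_i\times(0,t_i)\to X_i$ whose induced metric is $o(1)$-close in $C^2$ to $t^{-2}(dt^2+\frac14g_i)$.
\end{lemma}

\begin{proof}
Fix $i$ and let $\mathcal C=\{\beta=0\}\subset\cG_i$. A frame lies in $\mathcal C$ and has $s=t$ exactly when it maps $(0,1)$ to $\frac1{2t}\bX-t\bY$. So $\mathcal C/K=M_i\times(0,\infty)$. For flat $\R^n$, parallel frames give $\cG=\R^n\times G$, and $m$ restricts to the round probability measure on each leaf. The projection identifies $\mathcal C$ with $G$. It identifies $\mathcal C/K$ with hyperbolic space, with the metric $t^{-2}(dt^2+\frac14g)$.

Let $e\in\mathcal C$ lie over $(y,t)$. In an orbifold chart, extend $e$ to a section $\tilde e$ by parallel transport along the geodesics from $y$. Let $\chi_e$ be a standard radial cutoff on the ball of radius $Lt$ about $y$. Define two functions $f_e$ and $\mathcal J(e)$ by
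\[
f_e(\tilde e(y')\gamma)=\chi_e(y')\rho(\gamma),\qquad\mathcal J(e)(\tilde e(y')\gamma)=\chi_e(y')\sigma(\gamma).
\]
As $t\to0$, the metric $t^{-2}g_i$ converges in the charts to the flat metric, uniformly in $e$, and $\tilde e$ becomes parallel. A non-trivial element of a local group either moves the ball off itself or converges to a non-trivial element of $G$ of bounded order. By the choice of $r$, the translates of $f_e$ under the local group have disjoint supports. So both functions descend to $\cG_i$. The map $\mathcal J:\mathcal C\cap\{s<t_i\}\to L^2(\cG_i)$ is smooth and $K$-equivariant for small $t_i$.

In the flat model, $\chi_e\to1$ in $H^1$ of each leaf as $L\to\infty$, and $\mathcal J$ converges smoothly to the parametrization $G\to\Sigma$. Choose $L$ large and then $t_i$ small, both depending on $i$. For $t<t_i$ we then have $f_e\in\cS_i$ and $\|\mathcal J(e)-\bb(f_e)\|=o(1)$. Moreover, $\mathcal J$ is locally $o(1)$-close in $C^{10}$ to a parametrized copy of $\Sigma_0$. Compose $\mathcal J$ with the nearest point projection to $\cP_i$. The result is an equivariant local diffeomorphism, injective on balls of a fixed size, that induces the stated metric on the quotient.

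Suppose that $e$ and $e'$ have the same image. Then $\mathcal J(e)$ and $\mathcal J(e')$ are $o(1)$-close, so their supports meet. On the support of $\mathcal J(e)$ the ratio $s/t$ is bounded above and below in terms of $L$. Hence both frames are seen in a single flat model. There, closeness of the two functions forces $e'$ to be near $e$, modulo the local group. Local injectivity gives $e=e'$.
\end{proof}

We now discard all components of $X_i$ except the one that contains this end.

\subsection{A function with few negative directions}

\begin{lemma}\label{morse}
For almost all $i$ there is a smooth proper function $h:X_i\to\R$, bounded below, whose Hessian has trace at least $\frac14$ on every tangent subspace of dimension $\lfloor n/2\rfloor+1$.
\end{lemma}

\begin{proof}
For $y\in\cP_i$, define $\tau(y)\in\R$ by
\[
\int\tanh(\log U-\tau(y))\,y^2\,dm=0 .
\]
For a large constant $T$ put
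\[
h_0(y)=-\frac1a\log\int\min\big(U,Te^{\tau(y)}\big)\,y^2\,dm .
\]
Both functions are continuous and $K$-invariant. We shall obtain $h$ by smoothing $h_0$.

\emph{Step 1: the limit of $U$.} Let $y_i\in\cP_i$ converge to $\sigma_z$, and put $u_i=e^{-\tau(y_i)}U$. For $f\in\cA$, the sequence $f_i\tanh\log u_i$ is tame by \eqref{e:hardy}. By Lemma \ref{meas} there is a measurable function $u:\Sp^n\times Z\to[0,\infty]$ such that $f_i\vartheta(u_i)$ has class $f\vartheta(u)$ for every $\vartheta\in C[0,\infty]$. By \eqref{transl}, after a change on a null set,
\begin{equation}\label{uequi}
u(\gamma^{-1}x,z\gamma)=j_\gamma(x)^{-a}u(x,z).
\end{equation}

For $\vartheta(u)=\lambda u/(\lambda+u)$ with $\lambda>0$, Lemma \ref{calc}(ii) gives $\Delta\vartheta(u_i)\leq c_0\vartheta(u_i)$. Test this against $\varphi(x)f_i^2$ with $\varphi\geq0$. The terms containing $\nabla f_i$ tend to zero, since $\|f_i\beta\|$ is bounded. So $\vartheta(u(\cdot,z'))$ is a supersolution of $-\Delta+c_0$ on $\Sp^n$ for almost every $z'$. Let $\lambda\to\infty$ and use \eqref{uequi}. Either $u(\cdot,z)$ is a positive integrable supersolution, or it is identically $0$ or $\infty$. The last two cases are excluded by $\int\tanh(\log u)\,\sigma_z^2=0$.

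Thus $\nu=(-\Delta+c_0)u(\cdot,z)$ is a non-zero positive measure. Put $\bar u(z')=\int u(x,z')\,dx$. The Green's function of $-\Delta+c_0$ is a multiple of $|x-\xi|^{2-n}$, so on the orbit of $z$,
\begin{equation}\label{harnack}
u(\cdot,z')\geq c\,\bar u(z'),\qquad\|u(\cdot,z')\|_{L^{n/(n-1)}}\leq C\bar u(z').
\end{equation}

\emph{Step 2: the model function.} We have $(-\Delta+c_0)j_\gamma^a=c_0j_\gamma^{n-a}$. By \eqref{uequi}, up to a constant factor,
\[
\bar u(z\gamma)=\int j_\gamma^a\,d\nu=\int e^{-ab_\xi(\gamma K)}\,d\nu(\xi),
\]
where the $b_\xi$ are the Busemann functions of $\mathbb H^{n+1}=G/K$. Put $h_\nu=-\frac1a\log\bar u$. Its derivatives of each positive order are bounded independently of $\nu$. Write $\mathbb E$ for the average against the probability measure proportional to $e^{-ab_\xi}d\nu$. Since $\operatorname{Hess}b_\xi=g_{\mathbb H}-db_\xi^2$,
\[
\operatorname{Hess}h_\nu=g_{\mathbb H}-(1+a)\,\mathbb E[db_\xi^2]+a\,dh_\nu^2\geq g_{\mathbb H}-\tfrac n2\,\mathbb E[db_\xi^2].
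\]
The form $\mathbb E[db_\xi^2]$ is non-negative and has trace $1$. So the trace of $\operatorname{Hess}h_\nu$ on a subspace of dimension $\lfloor n/2\rfloor+1$ is at least $\frac12$.

\emph{Step 3: smoothing.} Let $y_i'\in\cP_i$ converge to $\sigma_{z'}$, with $z'\in zB_r$. Then $\tau(y_i')-\tau(y_i)$ converges to the number $\tau'$ with $\int\tanh(\log u-\tau')\sigma_{z'}^2=0$. By \eqref{harnack}, $e^{\tau'}$ is comparable to $\bar u(z')$, and
\[
\int\min(u,Te^{\tau'})\,\sigma_{z'}^2=\big(1+O(T^{-1/(n-1)})\big)\int\bar u\,\sigma_{z'}^2 .
\]
The function $\bar u$ is a Laplace eigenfunction on $\mathbb H^{n+1}$, and $\sigma$ is $\operatorname{Ad}K$-invariant. By the mean value property, the last integral is a fixed multiple of $\bar u(z')$. So near $y_i$, up to an additive constant, $h_0$ is uniformly within $O(T^{-1/(n-1)})+o(1)$ of $h_\nu$.

Let $h$ be the radial mollification of $h_0$ on $X_i$ at a small fixed scale $\ell$, defined with the exponential map. Its Hessian differs from that of $h_\nu$ by
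\[
O(\ell)+O(\ell^{-2}T^{-1/(n-1)})+o(1).
\]
Choosing first $\ell$ and then $T$ gives the required trace bound.

\emph{Step 4: properness.} Step 3 shows that $|h+\tau/a|\leq C$ on $X_i$. By \eqref{harnack}, and by \eqref{e:hardy} applied to a nearby element of $\bb(\cS_i)$, at least nine tenths of the mass of $y^2dm$ lies in
\[
\{|\log U-\tau(y)|\leq C,\ s\leq C,\ |\beta|\leq C\}
\]
for every $y\in\cP_i$. So $\tau$ is bounded above and $h$ is bounded below.

Now fix $i$ and a sublevel set of $h$. On it $\tau$ is also bounded below. The values of $s$ and $\beta$ at $e$ determine the tractor $e(0,1)$, so the displayed sets all lie in one compact subset of $\cG_i$. By Rellich's theorem, $\bb(\cS_i)$ is precompact in $L^2$ of this subset. Its elements are non-negative. Therefore any sequence in the sublevel set has a subsequence whose pairwise inner products are at least $\frac12\|\sigma\|^2$. Such a subsequence is bounded in $\cP_i$. Since $\cP_i$ is complete, the sublevel set is compact.
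\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $i$ for which the preceding conclusions hold and the errors $o(1)$ are small compared with $\eta$. Drop the index $i$. A complete Riemannian orbifold of non-positive curvature is the quotient of a Hadamard manifold by a discrete group \cite[III.$\mathcal G$.2.15--2.16]{BH}. So $X=\tilde X/\Gamma$.

By the density of invariant Morse functions \cite{Was}, applied to the action of $K$ on $\cP$, a small perturbation makes $h$ a Morse function. By Lemma \ref{morse} its indices are at most $n/2$. This proves (iv).

Lift $h$ to $\tilde X$. Its sublevel sets are cocompact. For a regular value $c$, Morse theory for $-h$ shows that $\tilde X$ is obtained, up to homotopy, from $\{h\geq c\}$ by attaching cells of dimension at least $n+1-\lfloor n/2\rfloor$. Since $\tilde X$ is contractible,
\begin{equation}\label{conn}
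\pi_j\big(\{h\geq c\}\subset\tilde X\big)\ \text{is trivial for }0\leq j<n/2 .
\end{equation}

Fix $t_0<t_i$. The set $M\times(0,t_0]$ of Lemma \ref{collar} is complete, and hence closed in $X$. It is non-compact, and its frontier is $M\times\{t_0\}$. For large $c$, the subset $\{h\geq c\}$ of $X$ is connected, meets this set and misses its frontier. It is therefore contained in it. So the complement of $M\times(0,t_0)$ in $X$ is compact.

Let $\cD$ be the preimage of this complement. It is a deformation retract of $\tilde X$, so it is connected. By Lemma \ref{collar} the principal curvatures of its boundary are close to $1$. A closed, connected, locally convex subset of a Hadamard manifold is convex. This proves (i) and (ii).

Finally, for large $c$ and then small $t$,
\[
\partial\cD\times(0,t)\subset\{h\geq c\}\subset\partial\cD\times(0,t_0).
\]
The composite inclusion is a homotopy equivalence, so \eqref{conn} implies (iii).
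\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\eta=\frac12$. The manifold $\partial\cD$ is connected and simply connected, and $M=\partial\cD/\Gamma$. So it is the universal orbifold cover, and $\pi_1^{orb}(M)=\Gamma$. A geodesic ray from an interior point of $\cD$ meets $\partial\cD$ at most once, and transversally. Radial projection therefore embeds $\partial\cD$ as an open subset of $\Sp^n$. This proves (i).

The group $\Gamma$ acts properly and cocompactly on the convex set $\cD$, which has curvature at most $-\frac12$. So $\Gamma$ is word hyperbolic. The Morse function gives an equivariant cell structure of dimension at most $n/2$, up to homotopy, on the contractible space $\tilde X$. This proves (ii).

In (iii), $\cD/\Gamma$ is a compact aspherical $(n+1)$-manifold. It has the homotopy type of a complex of dimension $k=\lfloor n/2\rfloor\geq3$, and hence of a finite complex of this dimension \cite{Wall1}. The Whitehead group of a torsion-free hyperbolic group vanishes \cite{BLR}, and $\pi_1(M)\to\pi_1(\cD/\Gamma)$ is an isomorphism. So $\cD/\Gamma$ is a thickening of this complex in the sense of Wall. Thickenings of dimension greater than $2k$ are classified by their stable tangent bundles \cite{Wall2}.
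\end{proof}

\section{The positive mass theorem for almost conformally flat ALE manifolds}\label{s:ale}

\begin{proof}[Proof of Theorem \ref{ale}]
Interpolate between $g$ and the flat metric on the annulus $\ell\leq|y|\leq2\ell$ of each end. This gives metrics $g_\ell$ that are flat near infinity. As $\ell\to\infty$ they converge to $g$ uniformly, and their curvature tensors converge in $L^{n/2}$. So the Weyl norms converge, and by H\"older's inequality so do the Yamabe constants.

Fix a large $\ell$. Inversion in each end conformally compactifies $g_\ell$ to a closed orbifold $M'$, adding one point with local group $\Gamma_k$ for each end. Points have zero capacity, so the Yamabe constant is unchanged. Thus $M'\in\mathfrak N(n,\mu,\eps)$.

By Corollary \ref{cor}, the universal cover of $M'$ is an open subset of $\Sp^n$. Removing the discrete preimage of the added points leaves it simply connected, so we obtain the universal cover $\tilde M$ of $M$. Each $\Gamma_k$ is the stabilizer of a removed point. This proves (i).

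Each end of $M$ therefore lifts to an asymptotically Euclidean end of $\tilde M$, whose mass is a positive multiple of the original mass. The manifold $\tilde M$ is complete and has $R\geq0$. It is spin, being an open subset of $\Sp^n$. By \cite[Theorem B]{CZ}, an asymptotically Euclidean end of a complete connected spin manifold with $R\geq0$ has non-negative mass, and zero mass occurs only for Euclidean space. If $\tilde M=\R^n$, then $\pi_1(M)$ preserves its only end, so it equals $\Gamma_k$. A finite group of Euclidean motions has a fixed point. Hence $\pi_1(M)$ is trivial, and (ii) follows.
\end{proof}

\section{Appendix}

\subsection{Allard's constancy lemma}

The following lemma is due to Allard \cite{All}. We recall the proof, in the form used in \cite{DR}.

\begin{lemma}\label{allard}
Let $\nu_i$ be non-negative measures of bounded mass on an open subset of $\R^k$, converging weakly to $\nu$. Suppose that
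\[
\Big|\int\partial_l\varphi\,d\nu_i\Big|\leq C\sup|\varphi|+\delta_i\sup|d\varphi|
\]
for all test functions $\varphi$ and all $l$, where $\delta_i\to0$. Then $\nu_i\to\nu$ locally in total variation.
\end{lemma}

\begin{proof}
After multiplying by a cutoff, we may assume that the supports lie in a fixed ball. Total variation is lower semicontinuous, so it suffices to treat mollifications of the $\nu_i$ at arbitrary scales tending to zero. By the Hahn--Banach theorem, $d\nu_i=\dv P_i+Q_i$, where $P_i,Q_i$ have bounded supports, $\|P_i\|_{L^1}\to0$ and $\|Q_i\|_{L^1}\leq C$. Then $\nu_i=u_i+v_i$ with
\[
u_i=\Delta^{-1}\dv\dv P_i,\qquad v_i=\Delta^{-1}\dv Q_i .
\]
The sequence $v_i$ is precompact in $L^1_{loc}$. The sequence $u_i$ tends to zero as distributions, and also in measure by the weak $(1,1)$ Calder\'on--Zygmund estimate. Its negative part is at most $|v_i|$, so it tends to zero in $L^1_{loc}$. Hence $u_i\to0$ in $L^1_{loc}$, and $\nu_i$ converges strongly.
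\end{proof}

\subsection{Equivariant smoothing}

\begin{lemma}\label{smooth}
Let $\Sigma_0$ be a compact smooth submanifold with boundary of a Hilbert space, with a base point at distance more than $r_1$ from its boundary. Let $\cS$ be a subset of a Hilbert space, invariant under a strongly continuous unitary representation of a compact group $K$. Suppose that for each $f\in\cS$ there is a congruent copy $\Sigma_f$ of $\Sigma_0$, with base point within $\delta$ of $f$, such that each point of $\cS$ or $\Sigma_f$ in $B(f,r_1)$ is within $\delta$ of the other set.

Then there is $r_2=r_2(\Sigma_0,r_1)>0$ such that, for small $\delta$, there is a closed $K$-invariant submanifold $\cP$ within distance $\Psi(\delta)$ of $\cS$ that in each ball $B(f,r_2)$ is a normal graph over $\Sigma_f$ of $C^{10}$ norm at most $\Psi(\delta)$. Here $\Psi(\delta)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
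For small $r_2$, the nearest point projection $p_f$ to $\Sigma_f$ is smooth on $B(f,100r_2)$, with uniform bounds on all derivatives. Let $N_f(y)=1-dp_f(p_f(y))$ be the orthogonal projection to the normal space at $p_f(y)$. For $|f-f'|<20r_2$, the maps $p_f$ and $p_{f'}$ are uniformly close on $B(f,30r_2)$. By interpolation, their derivatives of each fixed order are close on $B(f,20r_2)$. The same then holds for $N_f$ and $N_{f'}$.

Choose a maximal $r_2$-separated subset of $\cS$. The balls of radius $5r_2$ about its points have bounded multiplicity. Patch the maps $p_f$ and $N_f$ with a corresponding partition of unity, and average the results over $K$. The translates $k\Sigma_f$ satisfy the same hypothesis as the $\Sigma_f$. So we obtain equivariant maps $p$ and $\bar N$ on the $3r_2$-neighbourhood of $\cS$ that are close in $C^{11}$ to $p_f$ and $N_f$ on each $B(f,2r_2)$.

The operator $\bar N(y)$ is self-adjoint and close to a projection. Let $\Pi(y)$ be its spectral projection for the part of the spectrum near $1$, and put
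\[
\cP=\{y:\operatorname{dist}(y,\cS)<r_2,\ \Pi(y)(y-p(y))=0\}.
\]
This set is $K$-invariant. On $B(f,2r_2)$, the projection $N_f(y)$ is injective on the range of $\Pi(y)$. So the equation is equivalent to $N_f(y)\Pi(y)(y-p(y))=0$. On each normal fibre of $\Sigma_f$, this is a small perturbation of the equation $y-p_f(y)=0$. The implicit function theorem finishes the proof.
\end{proof}

\begin{thebibliography}{FIKLN}

\bibitem[Ak94]{Aku} K. Akutagawa, \emph{Yamabe metrics of positive scalar curvature and conformally flat manifolds}, Differential Geom. Appl. \textbf{4} (1994), 239--258.

\bibitem[Ak96]{Aku2} K. Akutagawa, \emph{Convergence for Yamabe metrics of positive scalar curvature with integral bounds on curvature}, Pacific J. Math. \textbf{175} (1996), 307--335.

\bibitem[ABKS]{ABKS} K. Akutagawa, B. Botvinnik, O. Kobayashi and H. Seshadri, \emph{The Weyl functional near the Yamabe invariant}, J. Geom. Anal. \textbf{13} (2003), 1--20.

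\bibitem[All]{All} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986), 1--28.

\bibitem[BEG]{BEG} T. N. Bailey, M. G. Eastwood and A. R. Gover, \emph{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. \textbf{24} (1994), 1191--1217.

\bibitem[BLR]{BLR} A. Bartels, W. L\"uck and H. Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. \textbf{172} (2008), 29--70.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

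\bibitem[CeZ]{CZ} S. Cecchini and R. Zeidler, \emph{The positive mass theorem and distance estimates in the spin setting}, Trans. Amer. Math. Soc. \textbf{377} (2024); arXiv:2108.11972.

\bibitem[CGY]{CGY} S.-Y. A. Chang, M. J. Gursky and P. C. Yang, \emph{A conformally invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES \textbf{98} (2003), 105--143.

\bibitem[CTZ]{CTZ} B.-L. Chen, S.-H. Tang and X.-P. Zhu, \emph{Complete classification of compact four-manifolds with positive isotropic curvature}, J. Differential Geom. \textbf{91} (2012), 41--80.

\bibitem[ChZ]{ChZ} B.-L. Chen and X.-P. Zhu, \emph{A conformally invariant classification theorem in four dimensions}, Comm. Anal. Geom. \textbf{22} (2014), 811--831.

\bibitem[CWY]{CWY} E. Chen, G. Wei and R. Ye, \emph{Ricci flow and a sphere theorem for $L^{n/2}$-pinched Yamabe metrics}, Adv. Math. \textbf{393} (2021), 108054.

\bibitem[DR]{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

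\bibitem[Den]{Deng} J. Deng, \emph{Locally conformally flat manifolds with positive scalar curvature: Kleinian groups, moduli spaces, and Euclidean rigidity}, arXiv:2609.02267.

\bibitem[FIKLN]{FIKLN} C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas and H. Narayanan, \emph{Reconstruction and interpolation of manifolds I: the geometric Whitney problem}, Found. Comput. Math. \textbf{20} (2020), 1035--1133.

\bibitem[HV]{HV} E. Hebey and M. Vaugon, \emph{Effective $L_p$ pinching for the concircular curvature}, J. Geom. Anal. \textbf{6} (1996), 531--553.

\bibitem[Ize]{Iz} H. Izeki, \emph{Convex-cocompactness of Kleinian groups and conformally flat manifolds with positive scalar curvature}, Proc. Amer. Math. Soc. \textbf{130} (2002), 3731--3740.

\bibitem[LeB]{LeB} C. LeBrun, \emph{Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys. \textbf{118} (1988), 591--596.

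\bibitem[Nay]{Nay} S. Nayatani, \emph{Patterson--Sullivan measure and conformally flat metrics}, Math. Z. \textbf{225} (1997), 115--131.

\bibitem[Nel]{Nel} E. Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959), 572--615.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. \textbf{92} (1988), 47--71.

\bibitem[TV]{TV} G. Tian and J. Viaclovsky, \emph{Moduli spaces of critical Riemannian metrics in dimension four}, Adv. Math. \textbf{196} (2005), 346--372.

\bibitem[Wa65]{Wall1} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. \textbf{81} (1965), 56--69.

\bibitem[Wa66]{Wall2} C. T. C. Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology \textbf{5} (1966), 73--94.

\bibitem[Wan]{Wang} X. Wang, \emph{On the structure of locally conformally flat orbifolds and ALE metrics}, arXiv preprint, November 2025.

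\bibitem[Was]{Was} A. G. Wasserman, \emph{Equivariant differential topology}, Topology \textbf{8} (1969), 127--150.

\end{thebibliography}
\end{document}
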